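# Exchange, Passing and Capture of Solitons in Offset Collisions of the Zakharov–Kuznetsov Equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two solitons of the 2+1 dimensional Zakharov–Kuznetsov equation with nearly equal speeds $1\pm\sigma$ and an arbitrary impact parameter $b$. Their effective interaction is derived from the equation, with error bounds. It is a Newtonian repulsion along the direction of propagation and an overdamped attraction across it. There is a threshold $b_c\sim2\log(1/\sigma)$: below it the solitons exchange their speeds, and above it they pass each other. Near $b_c$ they are temporarily captured, and they can leave with any half-difference of speeds between $2\sigma$ and a constant independent of $\sigma$. Thus a collision of arbitrarily similar solitons can radiate a fixed amount of energy. We also find the attraction time of two equal solitons placed side by side, and construct a pair at transverse distance $\sim\log|t|$.

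## I. Introduction

Solitons of non-integrable equations generally radiate when they collide. Since there are no explicit formulas, most of what is known about such collisions comes from computation.

For the Zakharov–Kuznetsov (ZK) equation [1], simulations show that the taller soliton grows at the expense of the shorter one [2] and that nearby solitons tend to merge [3]. Nakamula et al. [4] examined head-on and offset collisions with physics-informed neural networks. Their inverse analysis returned time-dependent coefficients, which they interpreted as an effective interaction emerging during the impact. They found the offset case the more drastic. The interaction was fitted to data and not derived.

On the rigorous side, the equation is globally well-posed [5], its solitons are asymptotically stable [6], and incoming multi-solitons exist and are unique [7]. The closest work to ours is that of Pilod and Valet [8], who extended the one-dimensional theory of Mizumachi [9] and Martel and Merle [10]. For speeds $1\pm\sigma$ and an impact parameter at most of order $\sigma$, they proved that the solitons exchange their speeds up to $O(\sigma^2)$, with a remainder $O(\sigma^{3/2})$ in $H^1$. Those collisions are almost elastic.

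Here we allow every impact parameter and prove that almost elasticity fails. However small $\sigma$ is, some offset collisions change the heights by a fixed amount and leave a remainder of fixed size. The cause is a transverse attraction with no one-dimensional analogue. It also yields a pair of equal solitons at logarithmic distance. Valet [7] anticipated such pairs by analogy with the generalized KdV solutions of Nguyen [11], whose distance is $2\log|t|$. Our pair is transverse and has half that distance, as in the damped Klein–Gordon equation [12].

Several tools are borrowed. Exponential weights come from Pego and Weinstein [13] and were used for two pulses in [9]. The dual virial argument comes from [14, 6]. A non-localized correction of the transverse position appears in [8]. We also use a spectral inequality of [6], stated in (4), whose published proof includes the numerical evaluation of one sign. Nothing else below depends on computation.

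Section II introduces the equation and proves a linear decay estimate. Section III states and proves the results. Section IV is a summary.

## II. Zakharov–Kuznetsov equation

In the frame moving with unit speed, the equation of [4] is
$$u_t+\partial_x(\Delta u-u+u^2)=0,\qquad \mathbf x=(x,y)\in\mathbb R^2. \tag{1}$$
It is globally well-posed in $H^1$ [5], and locally well-posed in $H^k$ for $k>1/2$, with persistence of regularity [15]. Solutions in $H^1$ conserve $\int u^2$ and
$$S(u)=\int\tfrac12|\nabla u|^2+\tfrac12u^2-\tfrac13u^3 .$$

Let $Q$ be the positive, radial, decreasing solution of $\Delta Q=Q-Q^2$. Put $Q_c=cQ(\sqrt c\,\cdot)$, $\Lambda Q_c=\partial_cQ_c$ and $M=\int Q^2$. The soliton $Q_{1+\mu}(x-\mu t,y)$ solves (1) and has speed $1+\mu$ in the rest frame. Scaling gives
$$\int Q_{1+\mu}^2=M(1+\mu),\qquad S(Q_{1+\mu})=\tfrac M4(1-\mu^2).$$

At infinity $Q\sim-Q'\sim\mathrm{const}\cdot r^{-1/2}e^{-r}$, and all derivatives of $Q$ are $O(r^{-1/2}e^{-r})$. We define the interaction potential and the transverse mobility by
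$$U(|z|)=\frac2M\int Q^2(\mathbf x)Q(\mathbf x+z)\,d\mathbf x,\qquad \gamma=\frac M\Gamma,\qquad \Gamma=\frac12\int\Big(\int Q_y\,dx\Big)^2dy>0 .$$
By dominated convergence, there is $A>0$ such that
$$U\sim-U'\sim Ar^{-1/2}e^{-r},\qquad U''=O(U)\qquad(r\to\infty). \tag{2}$$

The operator $L=1-\Delta-2Q$ satisfies $L\Lambda Q=-Q$ and $\ker L=\mathrm{span}\,\nabla Q$. Moreover,
$$\langle Lv,v\rangle\ge c\|v\|_{H^1}^2\quad\text{if }v\perp Q,\nabla Q, \tag{3}$$
$$\langle Lv,v\rangle\ge0\quad\text{if }v\perp\Lambda Q,\nabla Q. \tag{4}$$
Inequality (3) is classical [16]. Inequality (4) is obtained in [6] from the sign $\langle L^{-1}\Lambda Q,\Lambda Q\rangle<0$.

For $0<\sigma<1$ and $b\ge0$, let
$$R^0_b=Q_{1+\sigma}(x-\sigma t,y-b/2)+Q_{1-\sigma}(x+\sigma t,y+b/2).$$
By [7], there is a unique solution $u_b$ with $\|u_b-R_b^0\|_{H^1}\to0$ as $t\to-\infty$, and the convergence holds in every $H^k$.

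A solution close to two distant solitons has the standard decomposition [17]
$$u=R_1+R_2+\epsilon,\qquad R_j=Q_{1+\mu_j}(\cdot-z_j),\qquad \epsilon\perp R_j,\nabla R_j. \tag{5}$$
The parameters $\mu_j$ and $z_j=(x_j,y_j)$ are locally unique, continuous in $u\in H^1$, and $C^1$ in time. We write $R=R_1+R_2$ and
$$(X,Y)=z_1-z_2,\qquad r=|z_1-z_2|,\qquad \mu=\frac{\mu_1-\mu_2}2,\qquad h=\sqrt{\mu^2+U(r)} .$$
The decomposition can be continued as long as
$$\|\epsilon\|_{H^1}+|\mu_1|+|\mu_2|+1/r\le\delta, \tag{6}$$
where $\delta$ is a small constant. For $u_b$ we label the solitons so that $\mu\to\sigma$, $X-2\sigma t\to0$ and $Y\to b$ as $t\to-\infty$.

To control $\epsilon$ near the solitons, fix $\alpha=1/100$ and set $\|f\|_{H^k_\beta}=\|e^{\beta x}f\|_{H^k}$. Let $N=\{f\in L^2_\alpha:f\perp Q,\nabla Q\}$, and let $\Pi$ be the projection onto $N$ along $\mathrm{span}(\Lambda Q,\nabla Q)$.

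**Lemma 1.** *There are $\kappa,C>0$ such that every solution $\eta\in L^\infty_{\rm loc}N$ of $\eta_t=\Pi\partial_xL\eta+\Pi f$ satisfies*
$$e^{\kappa t}\|\eta(t)\|^2_{L^2_\alpha}+\int_{t_0}^te^{\kappa\tau}\|\eta\|^2_{H^1_\alpha}d\tau\le Ce^{\kappa t_0}\|\eta(t_0)\|_{L^2_\alpha}^2+C\int_{t_0}^te^{\kappa\tau}\|f\|^2_{H^{-1}_\alpha}d\tau .$$

*Proof.* Write $\Pi\partial_xL=A_0+B$ with $A_0=\partial_x(1-\Delta)$. The symbol of $e^{\beta x}A_0e^{-\beta x}$ has real part $-\beta(1-\beta^2+3\xi_1^2+\xi_2^2)$. Hence, for $0<\beta\le\alpha$ and $0\le\theta\le2$,
$$\|e^{tA_0}\|_{H^k_\beta\to H^{k+\theta}_\beta}\le C_\beta t^{-\theta/2}e^{-\beta t/2}. \tag{7}$$
The operator $B$ is $-2\partial_x(Q\,\cdot)$ plus an operator of finite rank. It is bounded from $L^2_\alpha$ to $H^{-1}_\alpha$ and compact into $H^{-3/2}_\alpha$.

Duhamel's formula therefore defines a semigroup $\mathcal T(t)$ that preserves $N$, with $\mathcal T(t)-e^{tA_0}$ compact. On $N$ it differs by a compact operator from $\Pi e^{tA_0}$, whose norm tends to zero. Such a quasi-compact semigroup decays exponentially unless its generator has an eigenvalue with $\mathrm{Re}\,\lambda\ge0$ [18, Sec. V.3].

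Suppose that $\eta\in N$ is a corresponding eigenfunction. Since $\partial_xL\eta\perp Q$,
$$\lambda\eta=\partial_xL\eta+a\cdot\nabla Q,\qquad a\in\mathbb C^2 .$$
We have $\eta=\int_0^\infty e^{-\lambda t}e^{tA_0}B\eta\,dt$, and $B\eta$ is exponentially localized. Iterating (7) gives $\eta\in H^k_\beta$ for all $k$ and all $0<\beta\le\alpha$.

*Case $\lambda=0$.* Pairing with $\int_{-\infty}^xQ_y\,dx'\in L^2_{-\alpha}$ gives $a_2\Gamma=0$. Then $L\eta=-a_1Q$, and pairing with $\Lambda Q$ gives $a_1=0$. So $\eta=2(1-\Delta)^{-1}(Q\eta)$ lies in $H^2$ and in $\ker L\cap N=\{0\}$.

*Case $\lambda\ne0$.* Put $\zeta=\eta-a\cdot\nabla Q/\lambda$ and $v=L\zeta$. Then
$$\lambda\zeta=v_x,\qquad\zeta\perp Q,\qquad v\perp\Lambda Q,\nabla Q .$$
It suffices to show that $\zeta\in\mathrm{span}\,\nabla Q$. Let $\omega=e^{2\beta x}$. Multiply $\lambda\zeta=v_x$ by $\omega\bar v$, integrate, and take real parts:
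$$\mathrm{Re}\,\lambda\int\omega\big(|\nabla\zeta|^2+(1-2Q)|\zeta|^2\big)+\beta\int\omega|v|^2=-2\beta\,\mathrm{Re}\int\omega v_x\bar\zeta_x\le C\beta. \tag{8}$$
Here $C$ does not depend on $\beta$. Indeed, $v_x=(1-\Delta)\zeta_x-2(Q\zeta)_x$, the second term is localized, and
$$\mathrm{Re}\int\omega\bar g(1-\Delta)g=\int\omega\big(|\nabla g|^2+(1-2\beta^2)|g|^2\big)\ge0 .$$

If $\mathrm{Re}\,\lambda>0$, let $\beta\to0$ in (8). Fatou's lemma gives $\zeta\in H^1$ and $\langle L\zeta,\zeta\rangle\le0$, and (3) concludes.

If $\mathrm{Re}\,\lambda=0$, then (8) gives $v\in L^2$. Thus
$$(1-\Delta)v_x=\lambda v+2Qv_x\in L^2 .$$
Pairing this equation with $v$ and using Plancherel's theorem gives $\int Q_x|v|^2=0$. Pairing it with $\omega v$ then gives
$$\int\omega\big(3|v_x|^2+|v_y|^2+(1-4\beta^2)|v|^2\big)=\int\Big(2\omega Q+\frac{\omega-1}\beta Q_x\Big)|v|^2\le2\int\omega Q|v|^2,$$
because $xQ_x\le0$. As $\beta\to0$ we obtain $v\in H^1$ and $\langle Lv,v\rangle+2\|v_x\|_{L^2}^2\le0$. By (4), $v_x=0$, so $\zeta=0$.

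There is thus no such eigenvalue. Together with (7), this gives $\|\mathcal T(t)\Pi\|_{H_\alpha^{-\theta}\to L^2_\alpha}\le Ct^{-\theta/2}e^{-\kappa t}$ for $\theta=0,1$. Young's inequality now bounds $\int e^{\kappa\tau}\|\eta\|^2_{L^2_\alpha}$ by the right side of the lemma. The rest follows from the energy inequality
$$\frac d{dt}\|\eta\|_{L^2_\alpha}^2+c\|\eta\|^2_{H^1_\alpha}\le C\|\eta\|^2_{L^2_\alpha}+C\|f\|^2_{H^{-1}_\alpha}.\qquad\square$$

## III. Analytical results

We call the collision $u_b$ *regular* if (5) and (6) hold for all $t$ and the following hold as $t\to+\infty$:

- $|X|\to\infty$ and $\|e^{\alpha(x-x_j)}\epsilon\|_{L^2}\to0$ for $j=1,2$;
- the $\mu_j$ converge, and $\sigma^+:=\lim|\mu|>0$.

A regular collision is an *exchange* if $X\to-\infty$, and a *passing* if $X\to+\infty$. The threshold $b_c$ is defined by
$$U(b_c)=\sigma^2,\qquad\text{so that}\qquad b_c=2\log\tfrac1\sigma-\tfrac12\log\log\tfrac1\sigma+O(1).$$

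**Theorem 1.** *There are constants $s_*,C,r_0>0$ such that the following holds for $0<\sigma\le s_*/2$.*

*(a) If $b\le b_c-C\sigma^{1/4}$, the collision is an exchange. If $b\ge b_c+C\sigma^{1/4}$, it is a passing. In both cases $\sigma^+=\sigma(1+O(\sigma^{1/4}))$.*

*(b) For any $b$, the collision is regular provided the distance $r$ never falls below $r_0$.*

*(c) For every $s\in[2\sigma,s_*]$, the window $|b-b_c|\le C\sigma^{1/4}$ contains both an exchange and a passing with $\sigma^+=s$. Their minimal distance satisfies $U(r_{\min})=s^2(1+O(s^{1/4}))$. The solitons travel abreast, with $|X|\le1$, on a time interval of length $(1+o(1))(\sigma^{-2}-s^{-2})/\gamma$ as $\sigma\to0$. Moreover, $\sigma^+>s_*/2$ on a nonempty open set of $b$.*

*In the regular collisions given by (a)–(c), the outgoing speeds are $1\pm\sigma^++O((\sigma^+)^2)$, and*
$$\|\epsilon(t)\|_{H^1}^2=M\big((\sigma^+)^2-\sigma^2\big)\big(1+O(\sigma^+)\big)+o(1)\qquad(t\to+\infty). \tag{9}$$

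Taking $s=s_*$ gives a change of heights and a remainder that stay bounded below as $\sigma\to0$.

**Theorem 2.** *There is a constant $r_1$ such that the solitons issued from $Q(x,y-b/2)+Q(x,y+b/2)$, with $b$ large, approach to distance $r_1$ at a time*
$$T_b=\frac{1+o(1)}{\gamma U(b)}\qquad(b\to\infty).$$
*Furthermore, (1) has an $H^1$ solution that satisfies, as $t\to-\infty$ and for some function $\bar x(t)$,*
$$\Big\|u(t)-\sum_\pm Q\big(x-\bar x(t),y\pm Y(t)/2\big)\Big\|_{H^1}\le C|t|^{-1/2},$$
$$Y(t)=\log|t|-\tfrac12\log\log|t|+\log(\gamma A)+o(1).$$

In the proofs we choose $\delta$ small, then $h_*$ much smaller, and put $s_*=h_*/4$. The constants $C$ do not depend on $\delta,h_*,\sigma,b$. Until Sec. III E we take $u=u_b$ and work on the maximal interval $(-\infty,T^*)$ on which (6) holds and $h<h_*$.

### A. Estimates of the radiation

Put $q=e^{-0.95r}$ and $\rho=e^{-0.9r}$. By (2), $q\le\rho\le Ch$. The functions $R_j$, $\Lambda R_j$ and their derivatives are $O(e^{-0.98|\mathbf x-z_j|})$. A product of one such function from each soliton is therefore
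$$O\big(q\,e^{-0.06|\mathbf x-\bar z|}\big),\qquad\bar z=(\bar x,\bar y)=(z_1+z_2)/2. \tag{10}$$
With $m_j=(\dot x_j-\mu_j,\dot y_j,-\dot\mu_j)$ and $DR_j=(\nabla R_j,\Lambda R_j)$, the remainder solves
$$\epsilon_t=\partial_x\big[(1-\Delta-2R)\epsilon-\epsilon^2-2R_1R_2\big]+\sum_jm_j\cdot DR_j. \tag{11}$$
Let $\ell_j=\|e^{\alpha(x-x_j)}\epsilon\|_{L^2}$.

**Lemma 2.** *On $(-\infty,T^*)$,*
$$\|\epsilon\|_{H^1}+|\mu_j|\le Ch,\qquad\ell_j+|m_j|\le C\rho .$$

The first bound improves (6). Hence $T^*<\infty$ is possible only if $h(T^*)=h_*$.

*Proof. Step 1: conservation laws.* We have $\int u^2=2M$ and $S(u)=\frac M2(1-\sigma^2)$. Expand both quantities using (5), (10) and $(1-\Delta)R_j-R_j^2=-\mu_jR_j$. With $\bar\mu=(\mu_1+\mu_2)/2$, this gives
$$2M\bar\mu=-\|\epsilon\|_{L^2}^2+O(q), \tag{12}$$
$$\int|\nabla\epsilon|^2+\epsilon^2-2R\epsilon^2-\tfrac23\epsilon^3=M(h^2+\bar\mu^2-\sigma^2)+O\big(q(|\mu_1|+|\mu_2|+\|\epsilon\|_{L^2})\big). \tag{13}$$
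By (3) and the usual partition of unity [17], the left side of (13) is at least $c\|\epsilon\|^2_{H^1}$. The first bound follows.

Differentiating the orthogonality conditions gives a linear system for $(m_1,m_2)$. Its diagonal blocks are uniformly invertible and its off-diagonal blocks are $O(q)$. Thus
$$|m_j|\le C\big(\min(\ell_j,\delta)+q\big),\qquad|\dot z_j|\le C\delta. \tag{14}$$

*Step 2: the weighted norms are finite.* Kato's identity [19] reads
$$\frac d{dt}\int u^2\psi=\int u^2(\psi_t-\psi_x+\psi_{xxx})-(3u_x^2+u_y^2)\psi_x+\tfrac43u^3\psi_x .$$
Take $\psi=E/(1+E/K)$, where $E=e^{2\alpha(x+t/2)}$ and $K$ is a constant. Then $\psi_t=\psi_x/2$, $0<\psi_x\le2\alpha\psi$ and $|\psi_{xxx}|\le4\alpha^2\psi_x$.

For very negative $t$ we have $\|u-R_b^0\|_{L^\infty}\le1/8$. The right side is then at most $C\int R_b^0E\le Ce^{\alpha(1-2\sigma)t}$. Also $\int u^2\psi\to0$ as $t\to-\infty$. Integrating and letting $K\to\infty$ gives
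$$\|u(t)\|^2_{L^2_\alpha}\le Ce^{2\alpha\sigma|t|}\qquad\text{for very negative }t. \tag{15}$$
The same identity and Gronwall's lemma give $u\in L^\infty_{\rm loc}L^2_\alpha\cap L^2_{\rm loc}H^1_\alpha$ on the whole time axis.

*Step 3: localization.* Let $n_k=\|e^{\alpha(x-\bar x)}\epsilon\|_{H^k}$, so that $\ell_j=e^{-\alpha(x_j-\bar x)}n_0$. Choose a smooth $\chi$ equal to $1$ on $[0,1/3]$ and to $0$ on $[2/3,\infty)$. Set $\chi_1=\chi(|\mathbf x-z_1|/r)$ and $\chi_2=1-\chi_1$. Their spatial derivatives and first time derivatives are $O(1/r)=O(\delta)$. Define
$$w_j(t,\mathbf x)=e^{\alpha(x_j-\bar x)}(\chi_j\epsilon)(t,\mathbf x+z_j).$$
By (11),
$$\partial_tw_j=\partial_xLw_j+e^{\alpha(x_j-\bar x)}m_j\cdot DQ+f_j .$$
The contributions to $\|f_j\|_{H^{-1}_\alpha}$ are as follows.

- The motion of $z_j$ and $\bar x$, and the replacement of $R$ by $Q(\cdot-z_j)$ on the support of $\chi_j$, give $C\delta n_0$.
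- Derivatives falling on $\chi_j$ produce an operator of order two with coefficients $O(\delta)$. They give $C\delta n_1$.
- The term $\partial_x\epsilon^2$ gives $C\|\epsilon\|_{L^4}\|e^{\alpha(x-\bar x)}\epsilon\|_{L^4}\le C\delta n_1$.
- The term $\partial_x(R_1R_2)$ gives $Cq$, by (10).
- The terms $m_j\cdot(\chi_jDR_j-DQ(\cdot-z_j))$ and $\chi_jm_i\cdot DR_i$, $i\ne j$, give $C\delta\sum_ie^{\alpha(x_i-\bar x)}|m_i|\le C\delta(n_0+e^{\alpha r/2}q)$, by (14).

Hence $\|f_j\|_{H_\alpha^{-1}}\le C\delta n_1+Ce^{-0.94r}$.

Since $\partial_xL$ preserves $\ker\Pi$, the function $\eta_j=\Pi w_j$ solves the equation of Lemma 1 with $f=f_j$. The orthogonality in (5) gives $\|w_j-\eta_j\|_{H^1_\alpha}\le C\delta n_0$. So $\sum_j\|\eta_j\|_{H^k_\alpha}$ is comparable to $n_k$ for $k=0,1$. We apply Lemma 1 and absorb the term $\delta n_1$:
$$n_0(t)^2\le Ce^{-\kappa(t-t_0)}n_0(t_0)^2+C\int_{t_0}^te^{-\kappa(t-\tau)}e^{-1.88r(\tau)}d\tau. \tag{16}$$
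By (15), the first term tends to zero as $t_0\to-\infty$, because $2\alpha\sigma<\kappa$. By (14), $|\dot r|\le\kappa/4$, so the integral is $O(e^{-1.88r(t)})$. Thus $\ell_j\le e^{\alpha r/2}n_0\le C\rho$, and (14) bounds $m_j$. $\square$

### B. The effective interaction

Let $P_j=\int_{-\infty}^x\partial_yR_j\,dx'$. This function and its derivatives in $\mathbf x$ and $\mu_j$ are bounded by
$$Ce^{-0.95|y-y_j|}\min\big(1,e^{0.03(x-x_j)}\big).$$
Their pairings with $\epsilon$ are therefore $O(\ell_j)$. We define the corrected offset
$$\tilde Y=Y-\Gamma^{-1}\langle\epsilon,P_1-P_2\rangle=Y+O(\rho).$$

**Lemma 3.** *On $(-\infty,T^*)$,*
$$\dot X=2\mu+O(\rho),\qquad\dot\mu=-\partial_XU+O(h\rho),\qquad\dot Y=O(\rho). \tag{17}$$
*Whenever $|X|\le|Y|$,*
$$\frac{d\tilde Y}{dt}=\gamma\,\partial_YU+O(h\rho). \tag{18}$$

*Proof.* The equations for $\dot X$ and $\dot Y$ are contained in Lemma 2.

Let $\Phi$ be $R_1$ or $P_1$. Then $\Phi_x$ lies in the kernel of $1+\mu_1-\Delta-2R_1$, and $\Phi_t+\mu_1\Phi_x$ is linear in $m_1$. So (11) gives
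$$\frac d{dt}\langle\epsilon,\Phi\rangle=\langle2R_1R_2+2R_2\epsilon+\epsilon^2,\Phi_x\rangle+\sum_jm_j\cdot\langle DR_j,\Phi\rangle+O(|m_1|\ell_1).$$
By Lemma 2 and (10), the terms with $R_2\epsilon$ and $\epsilon^2$ and the last term are $O(h\rho)$. Also
$$\langle2R_1R_2,\nabla R_1\rangle=\int R_2\nabla(R_1^2)=-\tfrac M2(\partial_XU,\partial_YU)+O(hq).$$

For $\Phi=R_1$, the left side vanishes and the sum equals $-\frac M2\dot\mu_1+O(q\rho)$. Hence $\dot\mu_1=-\partial_XU+O(h\rho)$.

For $\Phi=P_1$, parity in $y$ gives $\langle\partial_xR_1,P_1\rangle=\langle\Lambda R_1,P_1\rangle=0$, while $\langle\partial_yR_1,P_1\rangle=\Gamma+O(h)$. If $|X|\le|Y|$, then $|\langle DR_2,P_1\rangle|\le Ce^{-0.95r/\sqrt2}\le Ch$. Hence
$$\frac d{dt}\langle\epsilon,P_1\rangle=\Gamma\dot y_1-\tfrac M2\partial_YU+O(h\rho).$$

The second soliton obeys the same equations with the sign of $\nabla U$ reversed. Subtraction completes the proof. $\square$

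### C. Exchange, passing and capture

We introduce
$$J=\frac{X\mu}h,\qquad G=2\mu^2+|U'(r)|\frac{X^2}r,\qquad Z=\{t<T^*:G\le h^{5/2}\}.$$
Note that $|J|\le|X|\le r$. Since $U\le h^2$, (2) gives
$$r\rho\le Ch^{7/4}e^{-r/100}\le Ch^{7/4}e^{-|J|/100}. \tag{19}$$
When $h^2$ is differentiated using (17), the terms $\pm2\mu\,\partial_XU$ cancel. We obtain
$$|\dot h|/h+|\dot Y|\le C\rho,\qquad\dot J=G/h+O(r\rho). \tag{20}$$

*Motion outside $Z$.* There (19) and (20) give
$$\dot J\ge\frac G{2h}\ge\frac12h^{3/2},\qquad\rho\le Ch^{1/4}e^{-|J|/100}\dot J,\qquad\Big|\frac d{dt}h^{-1/4}\Big|\le Ce^{-|J|/100}\dot J. \tag{21}$$
Consider any interval, bounded or not, whose interior avoids $Z$. Since $J$ is monotone on it, $h^{-1/4}$ varies by $O(1)$ and $\int\rho\,dt=O(h^{1/4})$. For $\tau,t$ in such an interval,
$$h(t)=h(\tau)\big(1+O(h(\tau)^{1/4})\big),\qquad Y(t)=Y(\tau)+O(h(\tau)^{1/4}). \tag{22}$$

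*Capture.* Suppose $Z\ne\emptyset$. As $t\to-\infty$ we have $\mu,h\to\sigma$, so $Z$ is bounded below. Put $t_1=\min Z$ and $t_2=\sup Z$. We claim that
$$|X|\le h^{1/5},\qquad U(|Y|)=h^2\big(1+O(h^{1/4})\big)\qquad\text{on }[t_1,t_2). \tag{23}$$

On $Z$ we have $\mu^2\le h^{5/2}$. Hence $U(r)=h^2(1+O(h^{1/2}))$ and $r\le C|\log h|$. The definition of $G$ then gives
$$|X|\le Ch^{1/4}|\log h|^{1/2},\qquad|J|\le Ch^{1/2}|\log h|^{1/2}. \tag{24}$$
Since $r-|Y|\le X^2/r$, this proves (23) on $Z$.

On a gap between two points of $Z$, we have
$$|\dot X|\le C\sqrt G\le CGh^{-5/4}\le Ch^{-1/4}\dot J .$$
By (22), $h$ is nearly constant on the gap, and (24) bounds $J$ at both ends. So the bound on $X$ in (24) holds throughout the gap, with a larger constant. The second part of (23) extends to the gap by (22). This proves the claim.

Applying (22) on $(-\infty,t_1]$ and (23) at $t_1$, we find $Y(t_1)>0$ and
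$$Z\ne\emptyset\quad\Longrightarrow\quad|b-b_c|\le C\sigma^{1/4}. \tag{25}$$

On $[t_1,t_2)$, equation (18) applies. By (2), (19) and (23), it becomes
$$\frac{d\tilde Y}{dt}=\gamma U'(\tilde Y)\big(1+O(h^{1/4})\big),\qquad\frac d{dt}\frac1{U(\tilde Y)}=-\gamma\big(1+o(1)\big), \tag{26}$$
where $o(1)\to0$ uniformly as $h\to0$. Thus $U(\tilde Y)$ increases, and $t_2<\infty$. Combining this with (22) and (23) shows that $h$ is almost increasing:
$$h(\tau)\le\big(1+Ch(t)^{1/4}\big)h(t)\le1.1\,h(t)\qquad(\tau\le t<T^*). \tag{27}$$
By (22), this also holds if $Z=\emptyset$.

*Proof of (b) and (9).* If $T^*<\infty$, then (22) forces $Z\ne\emptyset$ and $h(t_2)\ge h_*/2$. Hence $U(r(t_2))\ge h_*^2/8$, and $r(t_2)$ is below a constant $r_0$.

If $T^*=\infty$, all late times lie outside $Z$. By (21), $h$ tends to a positive limit and $J$ grows at least linearly. Then $|X|\to\infty$, and $\rho$ decays exponentially. By Lemma 2, the $\mu_j$ converge and $\ell_j\to0$. So the collision is regular, with $\sigma^+=\lim h$.

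Since $\int R\epsilon^2\to0$ and $\|\epsilon\|_{H^1}\le C\sigma^+$, (12) and (13) give (9). They also give $\lim\bar\mu=O((\sigma^+)^2)$, which is the statement on the speeds.

*Proof of (a).* Outside the window, (25) gives $Z=\emptyset$. Then $T^*=\infty$, and for all $t$,
$$h=\sigma\big(1+O(\sigma^{1/4})\big),\qquad Y=b+O(\sigma^{1/4}).$$
If $X$ vanishes at some time, then $U(|Y|)\le h^2$ at that time, so $b\ge b_c-C\sigma^{1/4}$. For smaller $b$, $X$ stays negative and the collision is an exchange.

If $\mu$ vanishes at some time, then $U(r)=h^2$ at that time, so $b\le b_c+C\sigma^{1/4}$. For larger $b$, $\mu$ stays positive, and $J\to+\infty$ forces a passing. $\square$

### D. Dependence on the impact parameter

We now fix $\sigma$ and vary $b$ across the window.

**Lemma 4.** *If $T<T^*(b_0)$, then $T<T^*(b)$ for $b$ near $b_0$, and the parameters at time $T$ are continuous at $b_0$.*

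*Proof.* As long as $t<\min(0,T^*)$ and $X\le\sigma t$, Lemma 2 gives $|m_j|\le Ce^{0.9\sigma t}$. Integrating twice from $-\infty$ shows that the parameters differ from those of $R_b^0$ by $O(\sigma^{-2}e^{0.9\sigma t})$. This improves both $X\le\sigma t$ and $h<h_*$ up to a time $-T_\sigma$ independent of $b$. With (13) we obtain
$$\|u_b(t)-R_b^0(t)\|_{H^1}\le C_\sigma e^{0.45\sigma t}\qquad(t\le-T_\sigma). \tag{28}$$

Let $b_n\to b_0$. The conservation laws bound $u_{b_n}$ in $L^\infty H^1$. By local compactness, a subsequence converges weakly in $H^1$ at every time to a distributional solution $w$. This limit satisfies (28) with $b=b_0$.

Mollifying the equation and using $\int w^2w_x=0$ shows that $\int w^2$ is constant. By (28) it equals $2M$. The convergence is therefore strong in $L^2$, hence in $H^{3/4}$. Well-posedness in $H^{3/4}$ identifies $w$ with the $H^1$ solution issued from $w(0)$. The uniqueness in [7] gives $w=u_{b_0}$.

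Since $S(u_{b_n})=S(u_{b_0})$, the convergence is strong in $H^1$. By well-posedness it is locally uniform in time. Estimate (28) fixes the labels of the solitons at one early time, and continuity of the decomposition carries them to time $T$. $\square$

*Proof of (c).* Let $\mathcal B_\pm$ be the set of $b\ge0$ for which $T^*=\infty$, $\sigma^+<h_*/2$ and $X\to\pm\infty$. We first show that these sets are open in $[0,\infty)$ and that $\sigma^+$ is continuous on them.

Take $b_0\in\mathcal B_\pm$ and any $J_0\ge2$. Choose $T$ with
$$J(T)>J_0,\qquad\pm X(T)>0,\qquad h(T)<h_*/2 .$$
By Lemma 4, these inequalities hold for nearby $b$. Now $|J|<1$ on $Z$, and $J$ increases outside $Z$. So no later time belongs to $Z$, and $X$ cannot vanish again. By (21), $h^{-1/4}$ changes by at most $Ce^{-J_0/100}$ after time $T$. In particular $T^*=\infty$. Since $J_0$ is arbitrary, continuity and openness follow.

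By (a), $\mathcal B_-$ contains $0$ and $\mathcal B_+$ contains all large $b$. Let $[0,b_-)$ be the component of $\mathcal B_-$ that contains $0$. The two sets are open and disjoint, so $b_-$ belongs to neither. For $b=b_-$ we therefore have $T^*<\infty$ or $\sigma^+\ge h_*/2$. In both cases $h(T)>h_*/3$ at some time $T<T^*$.

By Lemma 4, the same holds for $b$ slightly below $b_-$. For such $b$, (27) gives $\sigma^+>h_*/4=s_*$. On the other hand, $\sigma^+<2\sigma$ at $b=0$. By the intermediate value theorem, $\sigma^+$ takes every value $s\in[2\sigma,s_*]$ on $[0,b_-)$. The same argument applies to the unbounded component of $\mathcal B_+$. Continuity gives the open set in (c).

When $\sigma^+=s\ge2\sigma$, (22) forces $Z\ne\emptyset$, so $b$ lies in the window by (25). By (22) and (23),
$$U(\tilde Y(t_1))=\sigma^2\big(1+O(\sigma^{1/4})\big),\qquad U(\tilde Y(t_2))=s^2\big(1+O(s^{1/4})\big),$$
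and the second formula also holds for $U(r(t_2))$. By (27), $U(r)\le h^2\le s^2(1+Cs^{1/4})$ at all times. This determines $r_{\min}$. Integrating (26) gives the stated length of $[t_1,t_2]$. $\square$

### E. Two equal solitons

*Proof of Theorem 2.* The solution is even in $y$. Uniqueness of (5) gives $X=\mu=0$ and $y_1=-y_2$, so $h^2=U(Y)$. The conserved quantities are
$$S(u)=\tfrac M2\big(1-U(b)\big),\qquad\int u^2=2M+O(e^{-0.95b}).$$

Consider $t\ge0$, as long as (6) holds, $h<h_*$ and $Y\le b+1$. Then (12) and (13) hold with $U(b)$ in place of $\sigma^2$. Kato's identity keeps the weighted norms finite, and (16) holds with $t_0=0$ and $n_0(0)=0$. So Lemmas 2 and 3 apply, and (26) follows.

Since $\tilde Y(0)=b$ and $\tilde Y$ decreases, the condition $Y\le b+1$ persists. By (26), $h$ reaches $h_*$ at a finite time $T_b$. At that time $Y=r_1$, where $U(r_1)=h_*^2$. Integrating (26) backward gives, uniformly in $b$,
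$$h(t)^{-2}=U(Y(t))^{-1}=\gamma(T_b-t)\big(1+o(1)\big)\qquad(T_b-t\to\infty). \tag{29}$$
Equation (26) also shows that $T_b\to\infty$ as $b\to\infty$. Setting $t=0$ in (29) proves the first assertion.

Now translate in $t$ and $x$ so that $T_b$ and $\bar x(T_b)$ become $0$, and let $b\to\infty$. By (14), the centers converge locally uniformly along a subsequence. Lemma 2 and (29) give
$$\Big\|u-\sum_jQ(\cdot-z_j)\Big\|_{H^1}\le C|t|^{-1/2}.$$
This bound and (29) pass to the weak limit. The limit therefore has $\int u^2=2M$, and it is an $H^1$ solution by the argument of Lemma 4. Finally, (2) and (29) give $AY^{-1/2}e^{-Y}=(1+o(1))/(\gamma|t|)$, which is the stated expansion. $\square$

### F. Interpretation of the interaction

The remarks in this subsection are not used in the proofs. For $|X|\le|Y|$, the leading terms of Lemma 3 are
$$\ddot X=-2\,\partial_XU,\qquad\dot Y=\gamma\,\partial_YU .$$
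The transverse law is of first order because $\int u\,dx$, the quantity $i_1(y)$ of [4], is conserved for each $y$. A soliton can move sideways only by leaving a compensating wake.

At the threshold, the relative motion stops on top of the barrier $X=0$. The slow transverse attraction then has time to raise the barrier from $\sigma^2$ to $s^2$. When the solitons finally slide off, on either side, their speeds differ by $2s$.

This interaction arises with the coefficients of (1) fixed and with $\int u^2$ and $S$ exactly conserved. The modulated coefficients proposed in [4] are not needed to produce a strongly inelastic offset collision.

## IV. Summary

We derived the interaction of two distant, nearly equal ZK solitons and followed their collision for every impact parameter, as long as they stay a fixed distance apart. Exchange and passing are separated by a window of width $O(\sigma^{1/4})$ around the solution of $U(b_c)=\sigma^2$. Inside it, every outgoing half-difference of speeds in $[2\sigma,s_*]$ occurs, and the radiation is given by (9). The almost elastic behavior proved in [8] is therefore not uniform in the impact parameter.

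The constant $s_*$ is small and not explicit, so the speeds $1$ and $0.25$ simulated in [4] are not covered. For nearly head-on collisions, the error bounds of [8] are sharper than those of Theorem 1(a). Whether captured solitons merge after coming within distance $r_0$ is not decided here.

## References

[1] V. E. Zakharov and E. A. Kuznetsov, Sov. Phys. JETP **39**, 285 (1974).

[2] H. Iwasaki, S. Toh and T. Kawahara, Physica D **43**, 293 (1990).

[3] C. Klein, S. Roudenko and N. Stoilov, J. Nonlinear Sci. **31** (2021); arXiv:2002.07886.

[4] A. Nakamula, K. Obuse, N. Sawado, K. Shimasaki, Y. Shimazaki, Y. Suzuki and K. Toda, arXiv:2412.20027.

[5] A. V. Faminskii, Differ. Equ. **31**, 1002 (1995).

[6] R. Côte, C. Muñoz, D. Pilod and G. Simpson, Arch. Ration. Mech. Anal. **220**, 639 (2016); arXiv:1406.3196.

[7] F. Valet, Trans. Amer. Math. Soc. **374**, 3177 (2021); arXiv:2005.08518.

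[8] D. Pilod and F. Valet, "Dynamics of the collision of two nearly equal solitary waves for the Zakharov-Kuznetsov equation," arXiv:2403.02262.

[9] T. Mizumachi, SIAM J. Math. Anal. **35**, 1042 (2003).

[10] Y. Martel and F. Merle, Invent. Math. **183**, 563 (2011).

[11] T. V. Nguyen, Nonlinearity **30**, 4614 (2017).

[12] R. Côte, Y. Martel, X. Yuan and L. Zhao, Commun. Math. Phys. **388**, 1557 (2021).

[13] R. L. Pego and M. I. Weinstein, Commun. Math. Phys. **164**, 305 (1994).

[14] Y. Martel, SIAM J. Math. Anal. **38**, 759 (2006).

[15] A. Grünrock and S. Herr, Discrete Contin. Dyn. Syst. **34**, 2061 (2014); L. Molinet and D. Pilod, Ann. Inst. H. Poincaré C **32**, 347 (2015).

[16] M. I. Weinstein, SIAM J. Math. Anal. **16**, 472 (1985); M. K. Kwong, Arch. Ration. Mech. Anal. **105**, 243 (1989).

[17] Y. Martel, F. Merle and T.-P. Tsai, Commun. Math. Phys. **231**, 347 (2002); D. Pilod and F. Valet, arXiv:2312.17721.

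[18] K.-J. Engel and R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations* (Springer, 2000).

[19] T. Kato, Adv. Math. Suppl. Stud. **8**, 93 (1983).
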